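\documentclass[a4paper,10pt,leqno]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{{\bf Remark}}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbf A}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\g}{\gamma}
\newcommand{\n}{\nabla}
\newcommand{\vk}{\varkappa}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}
\renewcommand{\div}{\operatorname{div}}

\begin{document}

\title{Initial traces, Harnack inequality and extinction for quasi-linear singular parabolic equations: necessary and sufficient conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}
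\maketitle

\begin{abstract}
For equations with measurable coefficients modelled on $u_t=\Delta_pu$, $1<p<2$, we bound nonnegative solutions by the Wolff potential of their initial trace. The bound holds also in the subcritical range $p\le \frac{2n}{n+1}$, where $L^1$--$L^\infty$ smoothing fails, and it leads to three characterizations. A Radon measure is an initial trace if and only if it vanishes on the sets of zero Bessel capacity $C_{p,1/(2-p)}$. Local boundedness, continuity and a backward Harnack inequality hold if and only if the trace lies in a capacitary Kato-type class. The extinction time is comparable to an explicit capacitary norm of the trace.
\end{abstract}

\bigskip
Keywords: quasi-linear singular parabolic equations, subcritical range, initial trace, Wolff potential, Harnack inequality, extinction.

\section{Introduction and main results}

This paper deals with nonnegative solutions to
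\begin{equation}\label{eq}
u_t-\div\A(x,\n u)=0,\qquad (x,t)\in\R^n\times(0,\infty),\quad n\ge2 .
\end{equation}
The vector field $\A(x,\zeta)$ is measurable in $x$ and continuous in $\zeta$. For some $1<p<2$ and $c_1,c_2>0$ it satisfies
\begin{equation}\label{str}
\begin{gathered}
\A(x,\zeta)\cdot\zeta\ge c_1|\zeta|^p,\qquad |\A(x,\zeta)|\le c_2|\zeta|^{p-1},\\
(\A(x,\zeta)-\A(x,\zeta'))\cdot(\zeta-\zeta')>0\quad(\zeta\ne\zeta'),\qquad
\A(x,\lambda\zeta)=|\lambda|^{p-2}\lambda\,\A(x,\zeta)\quad(\lambda\ne0).
\end{gathered}
\end{equation}
We call $n,p,c_1,c_2$ the data. The letter $\g$ stands for positive constants depending only on the data, and $a\simeq b$ means $\g^{-1}a\le b\le\g a$. Suprema and infima of functions are essential ones. We put
\[
p_*=\frac{2n}{n+1},\qquad \beta=\frac1{p-1},\qquad q=\frac1{2-p}.
\]
The exponents $\beta$ and $q$ are conjugate, and $p\le p_*$ exactly when $pq\le n$.

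A basic problem in regularity theory is to find the weakest assumptions under which solutions are locally bounded, continuous and subject to a Harnack inequality. For the Schr\"odinger equation, Aizenman and Simon \cite{AS} showed that the relevant assumption on the potential is the Kato condition. Liskevich and Skrypnik \cite{LS} obtained the three properties for degenerate parabolic equations ($p>2$) with lower order terms from nonlinear Kato classes. They combined the intrinsic Harnack theory of \cite{DGV1} with the iteration of Kilpel\"ainen and Mal\'y \cite{KM}. For measure data see \cite{LSS}, and for singular equations with Kato-type coefficients see \cite{Sk}.

When $p\le p_*$, all three properties can fail without any lower order term. Heuristically, if $u_t$ has the size of $u/t$, then \eqref{eq} is an elliptic equation with the potential $u^{2-p}/t$, and in this range the mass of $u$ does not control that potential. A Kato-type condition must then be imposed on the initial datum itself.

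The Cauchy problem for $u_t=\Delta_pu$, $1<p<2$, was studied by DiBenedetto and Herrero \cite{DH}; see also \cite[Chapter~XII]{DiB}. Every nonnegative solution has a Radon measure as its initial trace, and every nonnegative $f\in L^1_{loc}$ generates a solution. If $p>p_*$, every Radon measure is a trace and the solutions are locally bounded. Their global behaviour is described in detail in \cite{BSS}. If $p\le p_*$, a Dirac mass is not a trace, solutions can stay unbounded, and for $p<p_*$ they can vanish in finite time. This raises three questions.
\begin{enumerate}
\item Which measures are initial traces?
\item Which traces give locally bounded, continuous solutions obeying a Harnack inequality?
\item Which solutions vanish in finite time, and when?
\end{enumerate}

The answers we know of are sufficient conditions in terms of integrability. Data in $L^r_{loc}$ with $r>n(2-p)/p$ give locally bounded solutions \cite{DH}. These satisfy Harnack-type estimates whose constants depend on ratios of $L^r$ and $L^1$ means \cite{BIV,DGV2}. For $p<p_*$, data in $L^{n(2-p)/p}$, or in the corresponding Marcinkiewicz space, lead to extinction \cite{HV,V}.

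Two results for other equations are closest to ours. Pierre \cite{P} answered the first question for $u_t=\Delta u^m$, $0<m<1$, in terms of the capacity $C_{2,1/(1-m)}$. His argument uses the linearity of $\Delta$. In the elliptic case, Bidaut-V\'eron, Nguyen and V\'eron \cite{BNV} solved $p$-Laplace equations with power absorption, among them $u-\Delta_pu=\mu$, for measures that do not charge the null sets of a Bessel capacity. We answer all three questions for \eqref{eq}.

For a nonnegative Radon measure $\mu$ and $0<R\le\infty$ define the Wolff potential and its integral,
\[
W^R\mu(x)=\int_0^R\left(\frac{\mu(B_r(x))}{r^{n-p}}\right)^{\beta}\frac{dr}r,\qquad
\cE^R(\mu)=\int_{\R^n}W^R\mu\,dx,
\]
and a second potential
\[
\cF^R\mu(x)=\int_0^R\left(\frac{\mu(B_r(x))}{r^{n-pq}}\right)^{\beta-1}\frac{dr}r .
\]
Balls are open, functions are identified with measures, and $\mu_E$ is the restriction of $\mu$ to $E$. We write $C_{p,q}$ and $\dot C_{p,q}$ for the Bessel and Riesz capacities of order $p$ and exponent $q$ (see \cite{AH}). The central quantity is
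\begin{equation}\label{defT}
\cT(\mu,B_R(x_0))=\sup\left\{\left(\frac{\cE^R(\mu_E)}{\mu(E)}\right)^{p-1}:\ E\subset B_R(x_0)\ \text{Borel},\ \mu(E)>0\right\},
\end{equation}
with $\sup\emptyset=0$. It scales like time and increases with the ball. For $p<p_*$ the trace theorem \cite[Theorem~7.2.1]{AH}, together with Lemma~\ref{pot} below, gives
\begin{equation}\label{Tcap}
\cT(\mu,B)\simeq\sup\left\{\left(\frac{\mu(K)}{\dot C_{p,q}(K)}\right)^{2-p}:\ K\subset B\ \text{compact}\right\}.
\end{equation}

Since solutions may be unbounded, we specify their meaning. For a ball $D$ and $0\le f\in L^\infty(D)$, let $S_D(t)f$ be the weak solution to \eqref{eq} in $D\times(0,\infty)$ with initial value $f$ and zero lateral values, extended by zero outside $D$. We call such functions \emph{regular solutions}. For $0\le f\in L^1_{loc}(\R^n)$ let
\[
S(t)f=\lim_{k\to\infty}S_{B_k(0)}(t)\min(f,k).
\]
This increasing limit is the usual construction of a solution with locally integrable data, cf.\ \cite{DH}. By a \emph{solution} to \eqref{eq} we mean a family of nonnegative functions $u(t)=u(\cdot,t)\in L^1_{loc}(\R^n)$, $t>0$, such that
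\[
u(t+\tau)=S(t)u(\tau)\quad\text{for all }t,\tau>0 .
\]
The definition excludes functions with a hidden source, such as $|x|^{(p-n)/(p-1)}$ for the $p$-Laplacian. For $\A=a(x)|\zeta|^{p-2}\zeta$ it includes every nonnegative local weak solution, with no growth condition (Lemma~\ref{class}). Every solution has an \emph{initial trace}, that is, a Radon measure $\mu$ with $u(t)\to\mu$ vaguely as $t\to0$ (Lemma~\ref{trace}).

Our first result replaces the $L^1$--$L^\infty$ estimate.

\begin{theorem}\label{thmA}
Let \eqref{str} hold and let $u$ be a solution with initial trace $\mu$. Then for all $t,R>0$ and almost all $x$
\begin{equation}\label{wolff}
u(x,t)\le\g\,t^{-\frac1{p-1}}\,W^R\mu(x)+\g\left(\frac t{R^p}\right)^{\frac1{2-p}}.
\end{equation}
\end{theorem}

The next theorem identifies the initial traces.

\begin{theorem}\label{thmB}
Let \eqref{str} hold. For a nonnegative Radon measure $\mu$ on $\R^n$ the following are equivalent:
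\begin{itemize}
\item[\rm(a)] $\mu$ is the initial trace of a solution to \eqref{eq};
\item[\rm(b)] $\mu(K)=0$ for every compact set $K$ with $C_{p,\frac1{2-p}}(K)=0$;
\item[\rm(c)] $\cF^1\mu(x)<\infty$ for $\mu$-almost all $x$.
\end{itemize}
\end{theorem}

The third theorem shows that, up to constants, $\cT$ is the time after which the solution becomes regular.

\begin{theorem}\label{thmC}
Let \eqref{str} hold, let $u$ be a solution with initial trace $\mu$, and let $B_R=B_R(x_0)$. There is $\g_*>0$, depending only on the data, such that for all $t>T:=\g_*\cT(\mu,B_R)$
\begin{gather}
\sup_{B_{R/2}}u(\cdot,t)\le\g\left(\frac t{R^p}\right)^{\frac1{2-p}},\label{sup}\\
\sup_{B_{R/4}}u(\cdot,2t)\le\g\inf_{B_{R/4}}u(\cdot,t),\label{harn}
\end{gather}
and $u$ is locally H\"older continuous in $B_{R/2}\times(T,\infty)$. Conversely, for every $t>0$
\begin{equation}\label{conv}
\cT(\mu,B_{R/2})\le\g\Big(t+R^p\sup_{B_R}u(\cdot,t)^{2-p}\Big).
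\end{equation}
\end{theorem}

Letting $R\to0$ we get a theorem of Aizenman--Simon type.

\begin{corollary}\label{corD}
Under the conditions of Theorem~\ref{thmC} the following are equivalent:
\begin{itemize}
\item[\rm(i)] $u$ is locally bounded in $\R^n\times(0,\infty)$;
\item[\rm(ii)] $u$ is locally H\"older continuous in $\R^n\times(0,\infty)$;
\item[\rm(iii)] for all $x_0$ and $t>0$, inequality \eqref{harn} holds for all small $R$;
\item[\rm(iv)] $\lim_{R\to0}\cT(\mu,B_R(x_0))=0$ for all $x_0$.
\end{itemize}
More generally, $\inf\{t>0: u(t)\text{ is bounded near }x_0\}\simeq\lim_{R\to0}\cT(\mu,B_R(x_0))$.
\end{corollary}

Letting $R\to\infty$ we get the extinction time $T_e=\inf\{t>0:u(t)=0\}\in[0,\infty]$.

\begin{theorem}\label{thmE}
Let \eqref{str} hold with $1<p<p_*$, and let $u$ be a solution with initial trace $\mu$. Then
\[
T_e\simeq\sup\left\{\left(\frac{\mu(K)}{\dot C_{p,\frac1{2-p}}(K)}\right)^{2-p}:\ K\subset\R^n\ \text{compact}\right\}.
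\]
In particular, $u$ vanishes in finite time if and only if the supremum is finite.
\end{theorem}

\begin{remark}
By Lemma~\ref{pot}, $\cT(\mu,B_R)^\beta\le\g\sup_{B_R}\cF^R\mu$. So the nonlinear Kato condition $\lim_{R\to0}\sup_x\cF^R\mu(x)=0$ implies (iv). If $\mu$ is a nonzero compactly supported measure with $\mu(B_r(x))$ comparable to $r^d$ for small $r$ and $x$ in its support, then $\mu$ is a trace if and only if $d>n-\frac p{2-p}$. In that case the solutions are continuous, and for $p<p_*$ they vanish in finite time, although $\mu$ may be singular. For $p>p_*$, conditions (b), (c) and (iv) always hold, and \eqref{sup} becomes the classical smoothing estimate.
\end{remark}

\begin{remark}
The conditions on $\mu$ do not depend on $\A$, and the estimates hold for every solution with trace $\mu$. We do not prove that the trace determines the solution. The independence of $t$, the monotonicity and the homogeneity of $\A$ are all used in the proofs.
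\end{remark}

The proof of Theorem~\ref{thmA} has two steps. First we switch on the initial datum one dyadic annulus at a time, and show that the mass of $u(t)$ in a ball is controlled by the masses of $\mu$ in larger concentric balls (Lemma~\ref{mass}). Thus the Wolff potential can grow along the flow only by a bounded factor. Then we place a subsolution of an elliptic equation between two time slices of $u$ (Lemma~\ref{sand}), and apply the Kilpel\"ainen--Mal\'y estimate to it.

Section~\ref{aux} contains auxiliary material. Theorems~\ref{thmA} and~\ref{thmB} are proved in Sections~\ref{secA} and~\ref{secB}. Boundedness and continuity are proved in Section~\ref{secC}, and the Harnack inequality in Section~\ref{secH}. Section~\ref{secE} contains the proofs of \eqref{conv}, Corollary~\ref{corD} and Theorem~\ref{thmE}.

\section{Auxiliary material and integral estimates of solutions}\label{aux}

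We write $\av f{x,r}$ for the mean of $f$ over $B_r(x)$, and $\cM$ for the Hardy--Littlewood maximal operator. We fix $s=s(n,p)$ with
\[
p-1<s<\min\Big\{1,\frac{n(p-1)}{n-p}\Big\}.
\]

\subsection{The semigroup}

By the theory of monotone operators \cite{L}, a regular solution $v(t)=S_D(t)f$ exists, is unique and belongs to $C([0,\infty);L^2(D))$. It increases with $D$, and it satisfies $0\le v\le\|f\|_\infty$ and
\begin{equation}\label{contr}
\|(S_D(t)f-S_D(t)g)_+\|_1\le\|(f-g)_+\|_1,\qquad
c_1\iint|\n\min(v,M)|^p\,dx\,dt\le M\|f\|_1\quad(M>0).
\end{equation}
For $0<t_0<t_1$ and $\vk=(t_1/t_0)^q$, homogeneity gives $\vk v(t_0)=S_D(t_1)(\vk f)$. With \eqref{contr} this yields the B\'enilan--Crandall inequalities \cite{BC}
\begin{equation}\label{BC}
v(t_1)\le\vk\,v(t_0),\qquad\|v(t_1)-v(t_0)\|_1\le2(\vk-1)\|f\|_1 .
\end{equation}

We extend $S_D(t)$ by continuity to nonnegative $f\in L^1(D)$. Then $S(t)f=\sup_DS_D(t)f$. Interchanging suprema, one sees that $S(t)$ preserves order, commutes with increasing limits, does not increase the $L^1$ norm and is a semigroup. Its values are in $L^1_{loc}$ by \eqref{L1} below.

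If $u$ is a solution and $\eps>0$, then for $t\ge\eps$
\begin{equation}\label{appr}
v_k(t):=S_{B_k(0)}(t-\eps)\min(u(\eps),k)\ \uparrow\ u(t).
\end{equation}
In particular, the first inequality in \eqref{BC} holds for $u$.

The following lemma only serves to identify our class of solutions. Its hypothesis holds for $\A=a(x)|\zeta|^{p-2}\zeta$ with $c_1\le a\le c_2$.

\begin{lemma}\label{class}
Suppose in addition that
$|\A(x,\zeta)-\A(x,\zeta')|^{\frac p{p-1}}\le c_3(\A(x,\zeta)-\A(x,\zeta'))\cdot(\zeta-\zeta')$.
Then every nonnegative weak solution $u\in C(0,\infty;L^2_{loc})\cap L^p_{loc}(0,\infty;W^{1,p}_{loc})$ of \eqref{eq} is a solution in the above sense.
\end{lemma}

\begin{proof}
Define $v_k$ as in \eqref{appr}. By comparison, $z=u-v_k\ge0$. Choose $m>1$ with $\kappa:=pq(m+1)>n$, and put $\psi(z)=\min(z,z^m)$ and $\Psi(z)=\int_0^z\psi$. Then $\psi\le z\psi'$ and $z\psi\le(m+1)\Psi$.

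Let $\eta$ be a standard cut-off function for $B_{R/2}(0)\subset B_R(0)$, $R<k$. Test the equation for $z$ by $\psi(z)\eta^\kappa$. By the hypothesis and Young's inequality,
\[
\frac d{dt}\int\Psi(z)\eta^\kappa dx\le CR^{-p}\int\psi(z)z^{p-1}\eta^{\kappa-p}dx\le C\int\Psi(z)\eta^\kappa dx+CR^{n-\kappa}.
\]
In the last step we treated separately the sets where $z\ge(R\eta)^{-pq}$ and where $z<(R\eta)^{-pq}$. Apply Gronwall's lemma, let $k\to\infty$ and then $R\to\infty$. This gives $u(t)=S(t-\eps)u(\eps)$.
\end{proof}

\subsection{Auxiliary propositions}

Let $M^R\nu(x)=\sup_{r\le R}r^{p-n}\nu(B_r(x))$, and let $G_p$ and $I_p$ be the Bessel and Riesz kernels. The next lemma combines the Muckenhoupt--Wheeden and Wolff inequalities with the dual definition of capacity \cite[Sections~2.5, 3.6, 4.5]{AH}.

\begin{lemma}\label{pot}
For every nonnegative Radon measure $\nu$ and $0<R\le\infty$
\begin{equation}\label{MW}
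\cE^{2R}(\nu)\simeq\cE^R(\nu)\simeq\int(M^R\nu)^\beta dx\simeq\int\cF^R\nu\,d\nu .
\end{equation}
Moreover, $\cE^1(\nu)\simeq\|G_p*\nu\|_\beta^\beta$ and $\cE^\infty(\nu)\simeq\|I_p*\nu\|_\beta^\beta$. A compact set has positive $C_{p,q}$-capacity if and only if it supports a measure $\nu\neq0$ with $\cE^1(\nu)<\infty$.
\end{lemma}

We need the estimate of Kilpel\"ainen and Mal\'y \cite{KM} in its form for subsolutions; see \cite{Ma} and \cite[Theorem~4.27]{MZ}.

\begin{lemma}\label{KMl}
Let $\Phi\in W^{1,p}(D)\cap L^\infty(D)$ satisfy $-\div\A(x,\n\Phi)\le g$ weakly in $D$, where $0\le g\in L^\infty(D)$. Then for $l\ge0$ and almost all $x$ with $B_r(x)\Subset D$
\[
\Phi(x)\le l+\g\av{(\Phi-l)_+^s}{x,r}^{1/s}+\g W^rg(x).
\]
\end{lemma}

The two parabolic facts below hold for all $1<p<2$. They are the De Giorgi lemma and the $L^1$ Harnack inequality, see \cite[Chapter~3, Lemma~3.1, and Proposition~A.1.1]{DGV}.

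\begin{lemma}\label{DG}
{\rm(i)} There is $\nu_0\in(0,1)$, depending only on the data, with the following property. Let $N>0$ and $Q_\rho=B_\rho(y)\times(\tau-N^{2-p}\rho^p,\tau)$. If $w$ is a weak subsolution in $Q_\rho$, $0\le w\le N$ and $|\{w>N/4\}\cap Q_\rho|\le\nu_0|Q_\rho|$, then $w\le N/2$ in $Q_{\rho/2}$.

{\rm(ii)} If $v$ is a nonnegative weak solution in $B_{2r}(x)\times[t_1,t_2]$, then
\begin{equation}\label{L1}
\sup_{t_1\le t\le t_2}\av{v(t)}{x,r}\le\g\inf_{t_1\le t\le t_2}\av{v(t)}{x,2r}+\g\Big(\frac{t_2-t_1}{r^p}\Big)^q .
\end{equation}
\end{lemma}

Finally, for $r\le R$ set
\[
\mu_R^*(x,r)=\int_r^R\frac{\mu(B_\rho(x))}{\rho^n}\,\frac{d\rho}\rho .
\]
The function $r^p\mu^*_R(x,r)$ is the multiplicative convolution of $\rho^{p-n}\mu(B_\rho(x))1_{\rho<R}$ with a kernel of mass $1/p$. Since $\beta>1$, Minkowski's inequality gives
\begin{equation}\label{hardy}
\int_0^R\big(r^p\mu_R^*(x,r)\big)^\beta\frac{dr}r\le p^{-\beta}\,W^R\mu(x).
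\end{equation}

\subsection{Integral estimates of solutions}

\begin{lemma}\label{flux}
Let $v$ be a regular solution in $D\supset B_{2r}(x)$ and let $0\le t_1<t_2$. Put
\[
Y=\int_{B_{2r}(x)}v(t_2)\,dy,\qquad
\delta^s=\frac1{t_2-t_1}\int_{t_1}^{t_2}\av{v(t)^s}{x,2r}\,dt,\qquad
J=(t_2-t_1)\,r^{n-p}\delta^{p-1}.
\]
Then for all $\varphi\in C_0^1(B_r(x))$
\begin{equation}\label{fl}
\Big|\int\big(v(t_2)-v(t_1)\big)\varphi\,dy\Big|\le\g\,r\|\n\varphi\|_\infty\,(Y+J)^{\frac{p-1}p}J^{\frac1p}.
\end{equation}
\end{lemma}

\begin{proof}
We may assume $\delta>0$. Define $\alpha>0$ by $(1+\alpha)(p-1)=s$. Let $w=1+v/\delta$, and let $\eta$ be a standard cut-off function for $B_r(x)\subset B_{2r}(x)$. Integrating over $B_{2r}(x)\times(t_1,t_2)$, put
\[
I=\frac1\delta\iint|\n v|^pw^{-1-\alpha}\eta^p,\qquad X=\frac1r\iint|\n v|^{p-1}\eta^{p-1}.
\]
H\"older's inequality gives
\[
X\le I^{\frac{p-1}p}\Big(\delta^{p-1}r^{-p}\iint w^s\Big)^{\frac1p}\le\g I^{\frac{p-1}p}J^{\frac1p}.
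\]
Now test the equation by $w^{-\alpha}\eta^p$. Since $0\le\int_0^v(1+\sigma/\delta)^{-\alpha}d\sigma\le v$ and $w\ge1$, we obtain $I\le\g Y+\g X$. Hence $I\le\g(Y+J)$. It remains to note that the left-hand side of \eqref{fl} is at most $c_2r\|\n\varphi\|_\infty X$.
\end{proof}

By monotone convergence, \eqref{L1} and \eqref{fl} hold for $S(t)f$, and for every solution when $t_1>0$.

\begin{lemma}\label{trace}
Every solution $u$ has an initial trace $\mu$, and the trace of $S(t)f$ is $f$. Moreover, for all $x$, $r$ and $t$
\begin{equation}\label{low}
r^{p-n}\mu(B_r(x))\le\g r^p\av{u(t)}{x,4r}+\g\,t\,\av{\bar u}{x,4r}^{\frac{p-1}s},\qquad\text{where }\ \bar u=\frac1t\int_0^tu(\tau)^sd\tau .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{L1}, $u(t)$ is bounded in $L^1_{loc}$ for $0<t\le1$. So the right-hand side of \eqref{fl} is $O((t_2-t_1)^{1/p})$, and the first two claims follow. To get \eqref{low}, apply \eqref{fl} with $2r$ in place of $r$, with $t_2=t$ and with a cut-off function for $B_r(x)\subset B_{2r}(x)$. Then let $t_1\to0$.
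\end{proof}

\section{The potential estimate. Proof of Theorem~\ref{thmA}}\label{secA}

Although there is no $L^1$--$L^\infty$ estimate in general, there is one where the initial values are bounded.

\begin{lemma}\label{zero}
Let $v$ be a bounded weak solution in $B_r(x)\times(0,T)$, continuous in $L^2$ up to $t=0$, with $v(0)\le L$ in $B_r(x)$. Then
\[
\sup_{B_{r/2}(x)\times(0,T)}v\le L+\g\sup_{0<t<T}\av{(v(t)-L)_+}{x,r}.
\]
\end{lemma}

\begin{proof}
The function $w=(v-L)_+$, extended by zero for $t<0$, is a weak subsolution in $B_r(x)\times(-\infty,T)$. Let
\[
Y=\sup_t\int_{B_r(x)}w(t)\,dy,\qquad N(\rho)=\sup_{B_\rho(x)\times(0,T)}w .
\]
Take $\rho<\rho'\le r$, put $d=\rho'-\rho$ and $N=N(\rho')$, and suppose $N>0$. For $y\in B_\rho(x)$ and $\tau\le T$, the cylinder $Q_d$ of Lemma~\ref{DG}(i) lies in $B_{\rho'}(x)\times(-\infty,T)$, however long it is. Also
\[
|\{w>N/4\}\cap Q_d|\le\frac{4Y}{N|B_d|}\,|Q_d| .
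\]
So either $N\le\g Yd^{-n}$, or Lemma~\ref{DG}(i) applies in all these cylinders and $N(\rho)\le N/2$. In every case
\[
N(\rho)\le\tfrac12N(\rho')+\g Y(\rho'-\rho)^{-n}.
\]
Since $N(r)<\infty$, the standard iteration gives $N(r/2)\le\g Yr^{-n}$.
\end{proof}

\begin{lemma}\label{mass}
Let $u$ be a solution with initial trace $\mu$. Then for all $x$, $t>0$ and $0<r\le R/8$
\begin{equation}\label{ms}
\av{u(t)}{x,r}\le\g\,\mu_R^*(x,r)+\g\Big(\frac t{R^p}\Big)^q .
\end{equation}
\end{lemma}

\begin{proof}
Let $r_j=2^{-j-1}R$ and $B^j=B_{r_j}(x)$, $j\ge0$. Consider first a regular solution $v(t)=S_D(t)f$ with $D\supset B_R(x)$. Put
\[
v_j(\tau)=S_D(\tau)\big(f1_{D\setminus B^j}\big),\qquad L_j=\sup_{B^{j+2}\times(0,t)}v_j .
\]
The initial values of $v_0$ vanish in $B^0$. By \eqref{L1} and Lemma~\ref{zero} in $B^1$ we have $L_0\le\g(t/R^p)^q$.

In $B^{j+2}$ the initial values of $v_{j+1}$ vanish and $(v_{j+1}-L_j)_+\le v_{j+1}-v_j$. By \eqref{contr}, the last function has mass at most $\int_{B^j}f$ at each time. Lemma~\ref{zero} in $B^{j+2}$ with $L=L_j$ therefore gives
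\[
L_{j+1}\le L_j+\g\av f{x,r_j}.
\]
Using \eqref{contr} once more, $\int_{B^{j+2}}v(t)\le\int_{B^j}f+|B^{j+2}|L_j$. Thus
\begin{equation}\label{ms1}
\av{v(t)}{x,r_{j+2}}\le\g\sum_{i=0}^j\av f{x,r_i}+\g\Big(\frac t{R^p}\Big)^q .
\end{equation}

By \eqref{appr}, inequality \eqref{ms1} holds with $u(t)$ in place of $v(t)$ and $f=u(\eps)$, $\eps<t$. Moreover,
\[
\limsup_{\eps\to0}\av{u(\eps)}{x,r_i}\le\g r_i^{-n}\mu(\overline{B^i})\le\g\int_{r_i}^{2r_i}\frac{\mu(B_\rho(x))}{\rho^n}\frac{d\rho}\rho .
\]
Choosing $j$ with $r_{j+3}<r\le r_{j+2}$ we obtain \eqref{ms}.
\end{proof}

The next lemma converts the mass bound into a pointwise bound.

\begin{lemma}\label{sand}
Let $u$ be a solution, $0<t_0<t_1\le2t_0$, $\vk=(t_1/t_0)^q$, $l\ge0$ and $r>0$. Then for almost all $x$
\begin{equation}\label{sw}
u(x,t_1)\le\vk l+\g\av{(u(t_0)-l)_+^s}{x,r}^{1/s}+\g(t_1-t_0)^{-\beta}\,W^r[u(t_0)](x).
\end{equation}
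\end{lemma}

\begin{proof}
Let first $v$ be a regular solution in $D$, and assume only that $t_0<t_1\le3t_0$. Put $g=\vk v(t_0)$ and $h=t_1-t_0$. By \eqref{BC}, $v(t)\le g$ for $t_0\le t\le t_1$.

The set $\mathcal K=\{\psi\in W_0^{1,p}(D):\psi\le g\text{ a.e.}\}$ is closed and convex and contains $0$. So there is $\Phi\in\mathcal K$ with
\begin{equation}\label{VI}
\int_D\A(x,\n\Phi)\cdot\n(\psi-\Phi)\,dx\ge\frac\beta h\int_Dg\,(\psi-\Phi)\,dx\qquad\text{for all }\psi\in\mathcal K
\end{equation}
(see \cite{L}). Taking $\psi=\Phi_+$ we see that $\Phi\ge0$. Taking $\psi=\Phi-\varphi$ with $\varphi\ge0$ we see that
\begin{equation}\label{sub}
-\div\A(x,\n\Phi)\le\frac\beta h\,g\quad\text{in }D .
\end{equation}

We claim that $v(t_1)\le\Phi$. Let $\theta(t)=((t-t_0)/h)^\beta$, so that $\theta'=\frac\beta h\theta^{2-p}$. By homogeneity, $w=\theta v$ satisfies
\[
w_t=\theta^{2-p}\Big(\div\A(x,\n w)+\frac\beta h\,v\Big)\quad\text{in }D\times(t_0,t_1).
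\]
Put $z=(w-\Phi)_+$. Since $w\le g$, the function $\Phi+z(t)=\max(w(t),\Phi)$ lies in $\mathcal K$ for almost all $t$. By monotonicity and \eqref{VI},
\[
\int_D\A(x,\n w)\cdot\n z\,dx\ge\int_D\A(x,\n\Phi)\cdot\n z\,dx\ge\frac\beta h\int_Dgz\,dx .
\]
Testing the equation for $w$ by $z$ we get
\[
\frac12\frac d{dt}\int_Dz^2dx\le\frac\beta h\,\theta^{2-p}\int_D(v-g)z\,dx\le0 .
\]
As $z(t_0)=0$, it follows that $z(t_1)=0$, which is the claim. Thus
\[
v(t_1)\le\Phi\le\vk\,v(t_0).
\]
Lemma~\ref{KMl}, applied to \eqref{sub} with the level $\vk l$, gives \eqref{sw} for $v$ at almost all $x$ with $B_r(x)\Subset D$.

For a general solution, apply this to the functions $v_k$ in \eqref{appr} with $\eps\le t_0/2$. The number $\vk$ is then replaced by $((t_1-\eps)/(t_0-\eps))^q\le3^q$. Let $k\to\infty$ and then $\eps\to0$ along a sequence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Put $L=(t/R^p)^q$. Lemma~\ref{sand} with $t_0=t/2$, $t_1=t$, $l=0$ and $r=R/8$ gives
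\[
u(x,t)\le\g\av{u(t/2)}{x,R/8}+\g t^{-\beta}W^{R/8}[u(t/2)](x).
\]
By \eqref{ms} and \eqref{hardy},
\[
W^{R/8}[u(t/2)](x)\le\g W^R\mu(x)+\g(R^pL)^\beta .
\]
Here $t^{-\beta}(R^pL)^\beta=L$, because $(q-1)\beta=q$. By \eqref{ms} and the H\"older and Young inequalities,
\[
\av{u(t/2)}{x,R/8}\le\g\big(t^{-\beta}W^R\mu(x)\big)^{p-1}\frac t{R^p}+\g L\le\g t^{-\beta}W^R\mu(x)+\g L .
\]
These inequalities yield \eqref{wolff}.
\end{proof}

\section{Initial traces. Proof of Theorem~\ref{thmB}}\label{secB}

\subsection{Necessity: (a) implies (b)}

Sets of zero capacity have zero Lebesgue measure. So it suffices to consider the part $\mu_{sing}$ of $\mu$ that is singular with respect to Lebesgue measure. By the differentiation theorem for Radon measures,
\[
\lim_{r\to0}\frac1{\mu(B_r(y))}\int_{B_r(y)}u(1)\,dx=0\quad\text{for $\mu_{sing}$-almost all }y.
\]
Fix $\eps>0$, to be chosen in terms of the data. Then $\mu_{sing}$ is carried by countably many compact sets $F$, for each of which there is $r_0\le1$ with
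\begin{equation}\label{F}
\int_{B_r(y)}u(1)\,dx\le\eps\mu(B_r(y))\qquad\text{for }y\in F,\ r\le5r_0 .
\end{equation}
By Lemma~\ref{pot} it is enough to show that $M^{r_0}\mu_F\in L^\beta$ for each such $F$.

Let $B$ be a ball containing the $7$-neighbourhood of $F$. Let $\bar u$ be as in \eqref{low} with $t=1$, and put $H=(\cM(\bar u1_B))^{(p-1)/s}$. Since $1/s>1$, the maximal theorem and Jensen's inequality give
\[
\int H^\beta dx\le\g\int_B\bar u^{1/s}dx\le\g\int_0^1\!\!\int_Bu\,dx\,dt<\infty .
\]

Fix $x$ and put $m(r)=r^{p-n}\mu(B_r(x))$. Suppose that $r\le r_0$ and that $B_r(x)$ contains a point $y\in F$. Then $B_{4r}(x)\subset B_{5r}(y)\subset B_{6r}(x)$, so \eqref{low} and \eqref{F} give
\[
m(r)\le\g\eps\,m(6r)+\g H(x).
\]
Choose $\eps$ with $\g\eps=1/2$, and iterate until the radius exceeds $r_0$. We obtain $m(r)\le2\g H(x)+r_0^{p-n}\mu(B)$. Balls that miss $F$ do not contribute to $M^{r_0}\mu_F$. Hence
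\[
M^{r_0}\mu_F\le2\g H+r_0^{p-n}\mu(B)1_B\in L^\beta .
\]

\subsection{(b) implies (c)}

If (c) fails, there is a compact set $K$ with $\mu(K)>0$ on which $\cF^1\mu=\infty$. By (b) and Lemma~\ref{pot}, $K$ supports a measure $\nu\ne0$ with $\cF^1\nu<\infty$ $\nu$-almost everywhere. By the differentiation theorem, $\mu(B_r(x))/\nu(B_r(x))$ has a finite limit as $r\to0$ for $\nu$-almost all $x$. So $\cF^1\mu<\infty$ $\nu$-almost everywhere, a contradiction.

\subsection{Sufficiency: (c) implies (a)}

The function $\cF^1\mu$ is lower semicontinuous, so the sets $F_m=\{|x|\le m-1:\cF^1\mu(x)\le m\}$ are compact. The measures $\nu_m=\mu_{F_m}$ increase to $\mu$, and $W^1\nu_m\in L^1(\R^n)$ by \eqref{MW}. Let $D_m=B_m(0)$, let $\omega_k$ be standard mollifiers supported in $B_{1/k}(0)$, and put
\[
u_{m,k}(t)=S_{D_m}(t)(\omega_k*\nu_m).
\]

Fix $m$. Theorem~\ref{thmA}, applied to $S(t)(\omega_k*\nu_m)\ge u_{m,k}(t)$, and Jensen's inequality give
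\[
u_{m,k}(t)\le\g t^{-\beta}\,\omega_k*W^1\nu_m+\g t^q .
\]
So for each $t>0$ the sequence $(u_{m,k}(t))_k$ is equi-integrable in $D_m$. By \eqref{BC}, the maps $t\mapsto u_{m,k}(t)\in L^1(D_m)$ are locally equicontinuous on $(0,\infty)$. Consequently, if $M$ is large and $\delta$ is small, $u_{m,k}(t)$ is close in $L^1(D_m)$, uniformly in $k$, to
\[
\frac1\delta\int_t^{t+\delta}\min(u_{m,k}(\tau),M)\,d\tau .
\]
For fixed $M$ and $\delta$ these functions are bounded in $W_0^{1,p}(D_m)$ by \eqref{contr}. Hence $(u_{m,k}(t))_k$ is relatively compact in $L^1(D_m)$.

By the Arzel\`a--Ascoli theorem and a diagonal argument, there is one subsequence of $k$ along which $u_{m,k}(t)\to u_m(t)$ in $L^1(D_m)$ for all $m$ and all $t>0$. By \eqref{contr},
\[
u_m(t+\tau)=S_{D_m}(t)u_m(\tau),\qquad u_m\le u_{m+1}.
\]
Let $u=\sup_mu_m$. By \eqref{L1}, for all $r$ and $T$ the integrals $\int_{B_r(0)}u_{m,k}(t)\,dx$ are bounded uniformly in $t\le T$, in $k$ and in large $m$. So $u(t)\in L^1_{loc}$. Interchanging suprema we get
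\[
S(t)u(\tau)=\sup_j\sup_mS_{D_m}(t)u_j(\tau)=\sup_mS_{D_m}(t)u_m(\tau)=u(t+\tau),
\]
that is, $u$ is a solution.

Finally, let $\varphi\in C_0^1(\R^n)$. By \eqref{fl}, for $t\le1$ and large $m$
\[
\Big|\int\big(u_{m,k}(t)-\omega_k*\nu_m\big)\varphi\,dx\Big|\le Ct^{1/p},
\]
with $C$ independent of $m$, $k$ and $t$. Letting $k\to\infty$, $m\to\infty$ and $t\to0$ in turn, we find that the trace of $u$ is $\mu$.\qed

\section{Local boundedness and continuity of solutions}\label{secC}

The function $(R^p/t)^q\,u(x_0+Ry,t\tau)$ of $(y,\tau)$ solves an equation of the form \eqref{eq} with the same data. This change of variables replaces $\cT(\mu,B_R(x_0))$ by $t^{-1}\cT(\mu,B_R(x_0))$. So, to prove \eqref{sup}, we take $x_0=0$ and $R=1$, and show that $u(1)\le\g$ in $B_{1/2}$ if
\[
T_0:=\cT(\mu,B_1)
\]
is smaller than a constant depending only on the data. Put $\nu=\mu_{B_1}$ and $U=W^4\nu$. The next lemma is a local version of an inequality of Phuc and Verbitsky \cite{PV}.

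\begin{lemma}\label{WW}
We have $\|U\|_1\le\g T_0^{\beta+q}$, and $W^1U\le\g T_0^{\beta^2}U$ in $B_1$.
\end{lemma}

\begin{proof}
By \eqref{defT} and \eqref{MW}, for every Borel set $E$
\begin{equation}\label{test}
\cE^{32}(\nu_E)\le\g T_0^\beta\,\nu(E).
\end{equation}
Take $E=B_r(x)$ with $r\le8$. On the left keep only the points of $B_r(x)$ and the radii between $2r$ and $4r$. This gives
\begin{equation}\label{mor}
\big(r^{p-n}\nu(B_r(x))\big)^\beta\le\g T_0^\beta\,r^{-n}\nu(B_r(x)).
\end{equation}
In particular $\nu(B_1)\le\g T_0^q$, and the first claim follows from \eqref{test} with $E=B_1$.

Let $r\le1$ and $y\in B_r(x)$. Splitting the integral that defines $U(y)$ at the radius $r$, we get
\[
U(y)\le W^r\big[\nu_{B_{2r}(x)}\big](y)+\int_r^4\big(\rho^{p-n}\nu(B_{2\rho}(x))\big)^\beta\frac{d\rho}\rho .
\]
Average over $y$, using \eqref{test} for the first term and \eqref{mor} for the second. The result is
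\[
\av U{x,r}\le\g T_0^\beta\,\nu_8^*(x,r).
\]
By \eqref{hardy}, $W^1U(x)\le\g T_0^{\beta^2}W^8\nu(x)$. If $x\in B_1$, then $\nu(B_\rho(x))=\nu(B_1)$ for $\rho\ge2$, and so $W^8\nu(x)\le\g U(x)$.
\end{proof}

\begin{proof}[Proof of \eqref{sup}]
By Theorem~\ref{thmA} with $R=1/4$ there is $\g_0$, depending only on the data, such that
\[
u(1/2)\le\g_0U+\g_0\quad\text{in }B_{3/4}.
\]
Fix $b\in(0,1)$ with $b^{\beta-1}\le2^{-\beta}$ and $4^nb\le\frac12$. Let $\delta\in(0,\frac18]$, to be chosen below. For $k\ge0$ set
\begin{gather*}
t_k=1-2^{-k-1},\qquad r_k=4^{-k}\delta,\qquad \rho_0=\tfrac34,\qquad\rho_{k+1}=\rho_k-r_k,\\
a_k=\g_0b^k,\qquad l_k=\g_0(2t_k)^q(2-2^{-k}).
\end{gather*}
Then $\rho_k>\frac12$, $l_k\le2^{q+1}\g_0$ and
\begin{equation}\label{lk}
l_{k+1}\ge(t_{k+1}/t_k)^ql_k+\g_02^{-k-1}.
\end{equation}

We prove by induction that
\begin{equation}\label{ind}
u(t_k)\le a_kU+l_k\quad\text{in }B_{\rho_k}.
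\end{equation}
This is true for $k=0$. Assume it for some $k$. Apply Lemma~\ref{sand} between the times $t_k$ and $t_{k+1}$, with $l=l_k$ and $r=r_k$. Using Lemma~\ref{WW}, we find that in $B_{\rho_{k+1}}$
\[
u(t_{k+1})\le\Big(\frac{t_{k+1}}{t_k}\Big)^ql_k+\g a_kr_k^{-n}T_0^{\beta+q}+\g2^{k\beta}(l_kr_k^p)^\beta+\g2^{k\beta}a_k^\beta T_0^{\beta^2}U .
\]
By the choice of $b$, and since $2^\beta4^{-p\beta}\le\frac12$, the last three terms are bounded respectively by
\[
\g\,\delta^{-n}T_0^{\beta+q}\,2^{-k},\qquad\g\,\delta^{p\beta}\,2^{-k},\qquad\g\,T_0^{\beta^2}a_{k+1}U,
\]
with $\g$ independent of $k$, $\delta$ and $T_0$. First choose $\delta$ so that $\g\delta^{p\beta}\le\g_0/4$. Then require $T_0$ to be so small that $\g\delta^{-n}T_0^{\beta+q}\le\g_0/4$ and $\g T_0^{\beta^2}\le1$. By \eqref{lk}, inequality \eqref{ind} follows for $k+1$.

By \eqref{BC} and \eqref{ind}, $u(1)\le2^q(a_kU+l_k)$ in $B_{1/2}$ for every $k$. Since $U$ is finite almost everywhere and $a_k\to0$, we conclude that $u(1)\le2^{2q+1}\g_0$ in $B_{1/2}$. This proves \eqref{sup} and fixes $\g_*$.
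\end{proof}

To prove continuity, take $\eps>T$ in \eqref{appr}. By \eqref{sup}, the weak solutions $v_k\le u$ are bounded on compact subsets of $B_{R/2}\times(\eps,\infty)$ uniformly in $k$. By the H\"older estimate for bounded solutions \cite[Chapter~IV]{DiB} they are uniformly H\"older continuous on such sets. Hence so is their limit $u$.

\section{Harnack inequality}\label{secH}

We prove \eqref{harn}. After scaling, $x_0=0$ and $R=t=1$. By \eqref{sup}, $u\le N$ in $B_{1/2}\times[1,2]$, where $N$ depends only on the data. Put
\[
\sigma=\Big(\int_{B_{3/8}}u(3/2)^s\,dx\Big)^{1/s}.
\]

\medskip
{\it Claim 1.} $\sup_{B_{1/4}}u(2)\le\g\sigma$.

Let $\delta\in(0,\frac1{16}]$ and set
\[
t_k=\tfrac32+2^{-k-1},\quad r_k=4^{-k}\delta,\quad\rho_0=\tfrac14,\quad\rho_{k+1}=\rho_k+r_k,\quad N_k=\sup_{B_{\rho_k}}u(t_k).
\]
Then $\rho_k<\frac38$ and $N_k\le N$. Apply Lemma~\ref{sand} between the times $t_{k+1}$ and $t_k$, with $l=0$ and $r=r_k$. Since $u(t_{k+1})\le2^qu(3/2)$ by \eqref{BC}, we obtain
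\[
N_k\le\g r_k^{-n/s}\sigma+\g\big(2^kr_k^pN_{k+1}\big)^\beta\le\g\delta^{-n/s}4^{kn/s}\sigma+\g\delta^{p\beta}N^{\beta-1}N_{k+1}.
\]
Choose $\delta$ so that the coefficient of $N_{k+1}$ is at most $\frac12\,4^{-n/s}$. As the sequence $(N_k)$ is bounded, iteration gives $N_0\le\g\sigma$.

\medskip
{\it Claim 2.} $\sigma\le\g\inf_{B_{1/4}}u(1)$.

Let $v=v_k$ be as in \eqref{appr} with $\eps=1/2$. By \eqref{BC}, $v_t\le2qv$ in the sense of distributions for $t>1$. Also $v\le u\le N$ in $B_{1/2}\times[1,2]$. So for almost all $t\in(1,\frac32)$
\[
-\div\A(x,\n v(t))+2qN^{2-p}\,v(t)^{p-1}\ge0\quad\text{weakly in }B_{1/2}.
\]
Since $s<n(p-1)/(n-p)$, the weak Harnack inequality for such supersolutions \cite{T} gives
\[
\Big(\int_{B_{3/8}}v(t)^s\,dx\Big)^{1/s}\le\g\inf_{B_{1/4}}v(t).
\]
By \eqref{BC}, $v(3/2)\le2^qv(t)$ and $v(t)\le2^qv(1)\le2^qu(1)$. The claim follows on letting $k\to\infty$.

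\medskip
The two claims give \eqref{harn}.\qed

\section{The converse estimate and extinction}\label{secE}

\begin{proof}[Proof of \eqref{conv}]
We may assume that $N=\sup_{B_R}u(t)<\infty$. Let $\eta\in C_0(B_{R/2})$, $0\le\eta\le1$, and let $0<\eps<t$. Put
\[
f=\eta\,u(\eps),\qquad v(\tau)=S(\tau)f,\qquad t'=t-\eps .
\]
Then $v(t')\le u(t)\le N$ in $B_R$, and $\|v(\tau)\|_1\le\|f\|_1$ for all $\tau$.

If $r\le R/16$ and $B_r(x)$ meets $B_{R/2}$, then $B_{4r}(x)\subset B_R$. So \eqref{low}, applied to $v$ at the time $t'$, shows that on $\R^n$
\[
M^{R/16}f\le\g R^p\,\cM\big(v(t')1_{B_R}\big)+\g t\,(\cM\bar v)^{\frac{p-1}s},\qquad\bar v=\frac1{t'}\int_0^{t'}v(\tau)^sd\tau .
\]
Raise this to the power $\beta$ and integrate. By \eqref{MW} and the maximal theorem in $L^\beta$ and in $L^{1/s}$,
\[
\cE^{R/2}(f)\le\g R^{p\beta}\int_{B_R}v(t')^\beta dx+\g t^\beta\int\bar v^{1/s}dx\le\g\big(R^{p\beta}N^{\beta-1}+t^\beta\big)\|f\|_1 .
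\]
Note that $N^{\beta-1}=N^{(2-p)\beta}$. By Fatou's lemma, $\cE^{R/2}$ is lower semicontinuous under vague convergence. Letting $\eps\to0$ we therefore get
\[
\cE^{R/2}(\eta\mu)\le\g\big(t+R^pN^{2-p}\big)^\beta\int\eta\,d\mu .
\]
Letting $\eta$ decrease to $1_E$ gives the same bound for $\mu_E$ when $E\subset B_{R/2}$ is compact. By inner regularity it holds for all Borel sets $E\subset B_{R/2}$. This is \eqref{conv}, and the proof of Theorem~\ref{thmC} is complete.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corD}]
Let $\cT_0=\lim_{R\to0}\cT(\mu,B_R(x_0))$. If $t>\g_*\cT_0$, then $u(t)$ is bounded near $x_0$ by \eqref{sup}. If $u(t)$ is bounded near $x_0$, then \eqref{conv} with $R\to0$ gives $\cT_0\le\g t$. This proves the last assertion of the corollary.

By Theorem~\ref{thmC}, (iv) implies (i), (ii) and (iii). Each of (i), (ii) and (iii) implies that $u(t)$ is bounded near $x_0$ for arbitrarily small $t$, and hence implies (iv).
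\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmE}]
Let $\cT_\infty=\sup_R\cT(\mu,B_R(0))$. If $t>\g_*\cT_\infty$, then \eqref{sup} with $R\to\infty$ gives $u(t)=0$. If $u(t)=0$, then \eqref{conv} gives $\cT_\infty\le\g t$. So $T_e\simeq\cT_\infty$, and the theorem follows from \eqref{Tcap}.
\end{proof}

\end{document}
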